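\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Nat}{\mathbb N}
\newcommand{\FF}{\mathbf F}
\newcommand{\pl}[1]{\mathsf{#1}}
\newcommand{\pr}[1]{\textup{\textsc{#1}}}
\newcommand{\act}[1]{\langle #1\rangle}
\newcommand{\cash}{\pl{cash}}
\newcommand{\paint}{\pl{paint}}
\newcommand{\lex}{\le_{\mathrm{lex}}}
\newcommand{\OR}{\ \textbf{or}\ }
\newcommand{\local}{\textbf{local}\ }

\title{On Petri Nets with a Stack:\\ Reachability is Hyper-Ackermann-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of reachability, coverability, deadlock-freeness, termination and boundedness for Petri nets with a pushdown stack, a model that subsumes Petri nets with hierarchical inhibitor arcs. We prove that all five problems are hard for the hyper-Ackermannian class $\FF_{\omega^\omega}$, which matches the known upper bounds. With $O(d)$ places they are already $\FF_{\omega^d}$-hard, and so they are not primitive recursive in some fixed dimension. This confirms two conjectures of Czerwi\'nski, Jecker, Lasota, Leroux and Orlikowski. No lower bound beyond the Ackermannian one for ordinary Petri nets was known.
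\end{abstract}

\section{Introduction}

Petri nets cannot test a place for emptiness, and two unrestricted tests make them Turing-powerful. Much work has therefore gone into finding how much testing can be allowed, and at what cost. Reinhardt~\cite{Rei08} proved that reachability stays decidable when the inhibitor arcs follow a hierarchy on the places. Akshay, Chakraborty, Das, Jagannath and Sandeep~\cite{ACDJS17} showed that reset arcs can join this hierarchy, while general transfer arcs cannot.

A hierarchy of tests is a restricted use of a stack. Atig and Ganty~\cite{AG11} proved that nets with hierarchical inhibitor arcs are inter-reducible with nets controlled by context-free grammars of finite index. Dropping the restriction on the index gives \emph{pushdown nets}, also called pushdown VASS. They model recursive programs with unbounded counters, and they are the subject of this paper.

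Reachability in ordinary nets is Ackermann-complete~\cite{LS19,CO21,Ler21}. Guttenberg, Czerwi\'nski and Lasota~\cite{GCL25} showed that hierarchical inhibitor arcs do not raise this complexity. For pushdown nets, Guttenberg, Keskin and Meyer~\cite{GKM26} recently proved decidability, with a hyper-Ackermannian upper bound. Leroux, Praveen and Sutre~\cite{LPS14} had obtained the same bound for termination and boundedness in 2014. The lower bounds have stayed far below. Lazi\'c and Totzke~\cite{LT17} proved \textsc{Tower}-hardness, and Ackermann-hardness was later inherited from ordinary nets. The closest earlier result is due to Czerwi\'nski, Jecker, Lasota, Leroux and Orlikowski~\cite{CJLLO23}, who proved $\FF_d$-hardness of reachability with $\lfloor d/2\rfloor+6$ places. They conjectured that the problem is Ackermann-hard in some fixed dimension, and hyper-Ackermann-hard in general. We prove both conjectures.

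Pushdown nets can \emph{weakly} compute a hyper-Ackermannian number $A$, that is, produce any number of tokens up to $A$~\cite{LPS14,LPSS19}. The difficulty is to force a run to go all the way. For lossy systems one does so by weakly computing the inverse function, but pushdown nets cannot weakly compute such inverses~\cite{LPSS19}. For ordinary nets one nests amplifiers, but each level of nesting takes fresh places, and this stops at the Ackermann function.

Our construction forces the full computation by making it the cheapest way to do a task. The net has to process a large batch of tokens, and it pays for the work from a place called $\cash$. A recursive call may process its batch directly, or process half of it and pass a quarter to each of two subcalls. The prices are such that the cheapest strategy unfolds a call tree of hyper-Ackermannian size. Its cost per token is a sum over the tree which telescopes to $b-\gamma/A$, where $b$ and $\gamma$ are rationals of small size. We give the net a budget of $b$ per token. Then at most $\gamma/A$ per token is left over, and this amount can be attained. So the net enforces a ratio of $A$ between two places, and such a ratio pays for $A$ zero tests.

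Several ingredients are taken from earlier work. The use of a ratio to pay for zero tests is the multiplication-triple technique of Czerwi\'nski, Lasota, Lazi\'c, Leroux and Mazowiecki~\cite{CLLLM21}. The encoding of ordinals in places follows~\cite{LPS14,LPSS19}. The simulation of nested tests by a stack is from~\cite{AG11}, and weak computation of polynomials goes back to Rabin and Hack~\cite{Hack76}. The new part is the system of prices and the programs that enforce it.

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:results} states the results. Sections~\ref{sec:macros}--\ref{sec:other} contain the proofs. Two routine verifications are deferred to the appendix.

\section{Preliminaries}\label{sec:prelim}

\begin{definition}
A \emph{pushdown net} has finite sets of states, places, stack symbols and transitions. A transition changes the state, may push or pop one symbol, and adds an integer vector to the marking. It can fire only if the new marking is non-negative. The \emph{dimension} of the net is its number of places.
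\end{definition}

We write nets as \emph{programs}. A program is a context-free grammar whose terminals are integer vectors, and a \emph{run} applies a word of its language to a marking, keeping all places non-negative. The usual leftmost simulation of a grammar turns a program into a pushdown net with the same places. The terminal $\act{\pl p-1,\pl q+2}$ removes one token from $\pl p$ and adds two to $\pl q$. We write ``$;$'' for sequencing, \textbf{or} for choice and ${}^*$ for iteration. Places are set in sans-serif, and the name of a place also denotes its current number of tokens.

We use the fast-growing classes of Schmitz~\cite{Sch16}. Let $F_0(x)=x+1$, $F_{\alpha+1}(x)=F_\alpha^{x+1}(x)$ and $F_\lambda(x)=F_{\lambda(x)}(x)$ for limit ordinals $\lambda$. Here $(\beta+\omega^{i+1})(x)=\beta+\omega^i\cdot(x+1)$ and $\omega^\omega(x)=\omega^{x+1}$. Each $F_\alpha$ is increasing and satisfies $F_\alpha(x)>x$. For $\alpha\ge3$, let $\mathcal F_{<\alpha}$ consist of the functions computable in time bounded by a fixed iterate of some $F_\beta$ with $\beta<\alpha$. The class $\FF_\alpha$ contains the problems decidable in time $F_\alpha(p(n))$ for some $p\in\mathcal F_{<\alpha}$. Hardness refers to reductions in $\mathcal F_{<\alpha}$. The classes $\FF_\omega$ and $\FF_{\omega^\omega}$ are called Ackermann and hyper-Ackermann.

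These classes absorb elementary overheads~\cite[Section~4]{Sch16}: if $e$ is elementary and $p\in\mathcal F_{<\alpha}$, then $e\circ F_\alpha\circ p\le F_\alpha\circ p'$ for some $p'\in\mathcal F_{<\alpha}$. In particular, time may be measured on deterministic two-counter machines.

\section{Problem statements and main results}\label{sec:results}

\begin{definition}
For a pushdown net with an initial configuration, we consider the following questions.
\begin{itemize}
\item \pr{Reach}: Can a given configuration be reached?
\item \pr{Cover}: Can a given state be reached with at least a given marking?
\item \pr{DLFree}: Does every reachable configuration enable a transition?
\item \pr{Term}: Are all runs finite?
\item \pr{Bound}: Is the set of reachable configurations finite?
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
All five problems are $\FF_{\omega^\omega}$-complete for pushdown nets. For every $d\ge1$, they are $\FF_{\omega^d}$-hard for pushdown nets of dimension $O(d)$.
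\end{theorem}

For membership we rely on two published results: \pr{Reach} is decidable in hyper-Ackermannian time~\cite{GKM26}, and so are \pr{Term} and \pr{Bound}~\cite{LPS14}. The lower bounds do not use these results. They come from the following construction.

\begin{theorem}\label{thm:triple}
Given $d,n\ge1$, one can build in time polynomial in $d+n$ a program with $8d+O(1)$ places, including $\pl E$, $\cash$ and $\pl D$, such that the following holds for some integer $A\ge F_{\omega^d}(n-1)$.
\begin{itemize}
\item Every run from the empty marking ends with $\pl E\le A$, with $\pl D\ge A\cdot\cash$, and with all other places empty.
\item For arbitrarily large $C$, some such run ends with $(\pl E,\cash,\pl D)=(A,C,AC)$.
\end{itemize}
\end{theorem}

\subsection{Status of the reachability problem and contributions}

Table~\ref{tab:summary} compares Theorem~\ref{thm:main} with earlier results. The fast-growing classes form a strict hierarchy~\cite{Sch16}, so a full stack makes reachability strictly harder than hierarchical inhibitor arcs do. In particular, the reduction of Atig and Ganty has no multiply-recursive extension to grammars of unrestricted index.

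\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
 & Arbitrary dimension & Fixed dimension\\
\hline
Petri nets \cite{LS19,CO21,Ler21} & $\FF_\omega$-complete & primitive recursive\\
Hierarchical inhibitor arcs \cite{GCL25} & $\FF_\omega$-complete & primitive recursive\\
Pushdown nets, before \cite{CJLLO23,GKM26} & $\FF_\omega$-hard, in $\FF_{\omega^\omega}$ & $\FF_d$-hard with $\lfloor d/2\rfloor+6$ places\\
\hline
Pushdown nets, Theorem~\ref{thm:main} & $\FF_{\omega^\omega}$-complete & $\FF_{\omega^d}$-hard with $8d+O(1)$ places\\
\hline
\end{tabular}
\caption{Complexity of reachability.}\label{tab:summary}
\end{table}

The proof of Theorem~\ref{thm:triple} has three main steps.
\begin{itemize}
\item We \emph{put tolls on the edges} of a very large tree, so that a certain weighted sum of them telescopes (Section~\ref{sec:tree}).
\item We \emph{make a call pay the tolls of its own branch} (Section~\ref{sec:permits}). A call cannot read its branch from the stack, so it guesses the branch afresh. Tolls are paid in two currencies, cash and paint. The exchange rate differs from node to node, and at the rate of a given node a wrong turn costs more than it can save.
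\item We \emph{show that leaving tokens behind never pays} (Section~\ref{sec:sound}). All calls share the same places, so a run may leak tokens from one call to another. We price these places so that the total value of the marking cannot increase.
\end{itemize}

\section{Adding Hierarchical Resets to Programs}\label{sec:macros}

We introduce three constructs that add no power to programs.

For terminals $a,b$, the \emph{bracket} $[\,a\mid P\mid b\,]$ applies $a$ some number of times, runs $P$, and applies $b$ the same number of times. It is the nonterminal $X\to aXb\OR P$.

For a set $C$ of places, the \emph{scope} $\local C\,\{P\}$ runs $P$ and then resets the places of $C$. Some places of $C$ may be declared \emph{tested}. These are not reset, and the run blocks unless they are empty at the exit. We use scopes under three conditions. The sets of any two scopes are equal or disjoint. A scope for $C$ is never entered while another scope for $C$ is open. No token is put on $C$ outside its scopes. Thus $C$ is empty on entry.

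\begin{lemma}\label{lem:scope}
The scopes for a set $C$ can be eliminated with one extra place.
\end{lemma}
\begin{proof}
Add a place $\pl z$, and extend each terminal so that it preserves $\pl z+\sum_{\pl p\in C}\pl p$. Replace each scope by $[\,\act{\pl z+1}\mid P;R\mid\act{\pl z-1}\,]$, where $R$ removes any number of tokens from the untested places of $C$. The preserved sum is $0$ outside the scopes. If the bracket adds $j$ tokens, it can close only when $\pl z=j$, that is, when $C$ is empty. For large $j$, the place $\pl z$ does not block a given run of $P$.
\end{proof}

An \emph{instruction} $\act{\textit{constraints}:\textit{update}}$ chooses values in $\Nat$ for its variables, subject to the constraints, and then performs the update. Each constraint has the form $\ell\le q$. Here $\ell$ is a linear form in the variables, $q$ is a polynomial in the variables and the current contents of places, and both have non-negative rational coefficients. The update adds integer linear forms in the variables to some places, and must leave them non-negative. For instance, $\act{t\le\pl p\pl q:\pl r+t}$ adds at most $\pl p\cdot\pl q$ tokens to $\pl r$.

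\begin{lemma}\label{lem:instr}
Instructions can be eliminated. If the degrees and the numbers of variables, monomials and updated places in each instruction are bounded, then $O(1)$ extra places suffice for the whole program.
\end{lemma}
The proof is in Appendix~\ref{app:instr}. Our most frequent instruction is
\[
\pr{Mul}(\pl X,q)=\act{a\le\pl X,\ b\le qa:\ \pl X+b-a}.
\]
We allow $q$ to have a negative constant term, which is moved to the left-hand side. If $\pl X\le X$ and $q\le\hat q$ beforehand, where $\hat q\ge1$, then $\pl X\le\hat qX$ afterwards. If both hypotheses are equalities, the bound can be attained.

\section{Adding Tolls to a Fast-Growing Tree}\label{sec:tolls}

Fix $d,n\ge1$. Throughout, $K$ is a sufficiently large integer that does not depend on $d$ or $n$. The constants hidden in $O(1/K)$ and similar terms are absolute.

\subsection{The tree and its tolls}\label{sec:tree}

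A \emph{label} is a vector $\kappa\in\Nat^{\{0,\dots,d\}}$. Labels are ordered lexicographically, with index $d$ the most significant. The \emph{level} of $\kappa\ne0$ is the least $m$ with $\kappa(m)>0$. We write $e_i$ for the unit vectors and put $e_{-1}=0$.

\begin{definition}\label{def:tree}
Each node $x$ of our binary tree has a label $\kappa_x$, entry values $N_x,B_x$, exit values $N_x^+,B_x^+$, and a \emph{rate} $v_x$. We abbreviate
\[
s_x=\frac1{B_xN_x},\qquad s_x^+=\frac1{B_x^+N_x^+},\qquad M_x=\frac K{s_x},\qquad \varepsilon_x=\frac{s_x}{M_x(N_x+1)}.
\]
The root $o$ has $\kappa_o=ne_d$, $N_o=n$, $B_o=2Kn$ and $v_o=1/2$. If $\kappa_x=0$, then $x$ is a leaf and its exit values equal its entry values. If $\kappa_x$ has level $m$, then $x$ has a left child $l$ and a right child $r$, with
\begin{align*}
\kappa_l=\kappa_r&=\kappa_x-e_m+(N_x+1)e_{m-1}, & (N_l,B_l)&=\bigl(3N_x,\ KM_x(N_x+1)B_x\bigr),\\
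v_l&=v_x(1+4/M_x), & (N_r,B_r)&=(N_l^+,B_l^+),\\
v_r&=v_x(1-5/M_x), & (N_x^+,B_x^+)&=(N_r^+,4B_r^+).
\end{align*}
\end{definition}

Labels decrease strictly along branches, so the tree is well defined and finite by induction on labels. Put $A=B_o^+N_o^+$. The next lemma is proved in Appendix~\ref{app:growth}.

\begin{lemma}\label{lem:growth}
$A\ge N_o^+\ge F_{\omega^d}(n-1)$.
\end{lemma}

The \emph{tolls} for entering the children $l,r$ of $x$ are the following affine functions of a rate $v$:
\[
\ell_l(v)=s_x,\qquad \ell_r(v)=s_x\,\frac{N_x+v/v_x}{N_x+1}.
\]
Let $c_x(v)$ be $1/n$ plus the sum of the tolls on the path from $o$ to $x$. Write $c_x(v)=c_x(0)+\sigma_xv$.

\begin{lemma}\label{lem:est}
Let $y$ be an internal node.
\begin{enumerate}
\item[(a)] The sum of $s_z$ over a downward path is at most $1/(Kn^2)$. If the path consists of proper descendants of $y$, the sum is at most $\varepsilon_y/K$.
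\item[(b)] All rates lie in $[\frac13,\frac23]$. For $v$ in this interval, the tolls of the children of $y$ lie in $[\frac34s_y,2s_y]$. Moreover, $0\le\sigma_x\le\frac1{64}$ for all $x$.
\item[(c)] If $y',y''$ are the two children of $y$ and $z$ is in the subtree of $y'$, then $\ell_{y''}(v_z)\ge\ell_{y'}(v_z)+3\varepsilon_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The children $l,r$ of $y$ satisfy $s_r\le s_l=\varepsilon_y/(3K)\le s_y/2$, and $s_o=1/(2Kn^2)$. This gives (a). An edge out of a node $w$ changes the rate by a factor within $1\pm5s_w/K$, so (b) follows from (a). For the same reason, $v_z/v_{y'}$ lies within $1\pm10\varepsilon_y/K^2$, and $\varepsilon_y\le1/M_y$. Hence $v_z/v_y\ge1+3/M_y$ if $y'=l$, and $v_z/v_y\le1-3/M_y$ if $y'=r$. Now (c) follows from $\ell_r(v)-\ell_l(v)=s_y(v/v_y-1)/(N_y+1)$.
\end{proof}

Put $\gamma=(8+9/K)/16$ and $\zeta=20-4\gamma/(3K)$. The \emph{nominal cost} of a node $x$ is
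\[
L_x=c_x(v_x)+\gamma(s_x-s_x^+).
\]
Thus $L_x=c_x(v_x)$ at a leaf, and $L_o=1/n+\gamma s_o-\gamma/A$ at the root. For an internal node $x$ with children $l,r$, put
\[
C_x=7c_x(v_x),\qquad C'_x=c_x(v_l)+9/M_x+\zeta\varepsilon_x .
\]
The constants were chosen to make the following identity exact.

\begin{lemma}\label{lem:identity}
$16L_x=C_x+4L_l+C'_x+4L_r$.
\end{lemma}
\begin{proof}
We have $c_l(v_l)=c_x(v_l)+s_x$ and $c_r(v_r)=c_x(v_r)+s_x-5\varepsilon_x$. Since $s_l^+=s_r$, the right-hand side equals
\[
\bigl(7c_x(v_x)+5c_x(v_l)+4c_x(v_r)\bigr)+(8+9/K)s_x+(\zeta-20)\varepsilon_x+4\gamma s_l-4\gamma s_r^+ .
\]
The first term is $16c_x(v_x)$, because $c_x$ is affine and $7v_x+5v_l+4v_r=16v_x$. The second is $16\gamma s_x$. The third and fourth cancel, because $s_l=\varepsilon_x/(3K)$. Finally, $s_r^+=4s_x^+$.
\end{proof}

\subsection{Walking the tree}\label{sec:walk}

We keep a label in places $\pl k=(\pl k_0,\dots,\pl k_d)$, and the entry values in places $\pl N$ and $\pl B$. The place $\pl N$ has a helper $\bar{\pl N}$. When we state an upper bound on $\pl N$ in a proof, we count the tokens of $\bar{\pl N}$ too. When we state an exact value, $\bar{\pl N}$ is empty. Define
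\begin{align*}
\pr{Expand}_m\{P\}={}&\bigl[\,\act{\pl N-1,\bar{\pl N}+1,\pl k_{m-1}+1}\ \big|\\
&\quad\act{\pl k_{m-1}+1};\ \act{\bar{\pl N}-1,\pl N+3}^*;\ P;\ \act{\pl k_{m-1}-1}\ \big|\ \act{\pl k_{m-1}-1}\,\bigr],\\
\pr{Down}_m\{P\}={}&\act{\pl k_m-1};\ \pr{Expand}_m\{P\};\ \act{\pl k_m+1},
\end{align*}
where updates of $\pl k_{-1}$ are omitted. So $\pr{Expand}_m$ lends at most $\pl N+1$ tokens to $\pl k_{m-1}$ for the duration of $P$, and at most triples $\pl N$ before $P$ starts. Both maxima can be attained together.

A run may lend too few tokens, or work at the wrong level. To cover such runs, say that $(\pl k,\pl N)$ \emph{fits} the node $x$ if $\pl k\lex\kappa_x$, $\pl N\le N_x$, and $\pl k_i\le N_x$ for all $i$.

\begin{lemma}\label{lem:fit}
Suppose $(\pl k,\pl N)$ fits $x$, and a run removes a token from $\pl k_m$ and then enters $\pr{Expand}_m\{P\}$. Then $x$ is internal, and $(\pl k,\pl N)$ fits both children of $x$ when $P$ starts.
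\end{lemma}
\begin{proof}
Let $k$ be the old label and $k'=k-e_m+je_{m-1}$ the new one, so that $j\le N_x+1$. As $0\ne k\lex\kappa_x$, the node $x$ is internal. Let $\mu$ be the level of $\kappa_x$, and $\kappa'$ the label of its children. The entries of $k'$ and the new value of $\pl N$ are at most $3N_x$. It remains to show $k'\lex\kappa'$.

If $k=\kappa_x$, then $m\ge\mu$ and the claim is immediate. Otherwise, the highest index at which $k$ and $\kappa_x$ differ is at least $\mu$. So on the indices $\ge\mu$, the label $k$ is lexicographically at most $\kappa'$. If $\mu>0$, then also $k(\mu-1)\le N_x<\kappa'(\mu-1)$. Hence $k'\lex k\lex\kappa'$.
\end{proof}

Let $\pl M$ abbreviate the polynomial $K\pl B\pl N$, and let $\pl Q$ abbreviate $K\pl M(\pl N+1)$. We shall keep further places $\pl U_i,\pl W_i$ ($0\le i\le d$) proportional to $\pl B$. Let $\pr{Scale}(q)$ apply $\pr{Mul}(\cdot,q)$ to each of these and finally to $\pl B$. Define
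\[
\pr{Walk}\ \to\ \textbf{skip}\OR\pr{Scale}(\pl Q);\ \pr{Down}_m\{\pr{Walk};\pr{Walk}\};\ \pr{Scale}(4)\qquad(0\le m\le d).
\]

\begin{lemma}\label{lem:walk}
Suppose $(\pl k,\pl N)$ fits $x$, $\pl B\le B_x$, and each $\pl X\in\{\pl U_i,\pl W_i\}$ satisfies $\pl X\le\eta_{\pl X}B_x$ for some $\eta_{\pl X}\ge0$. Then every run of \pr{Walk} restores $\pl k$ and ends with $\pl N\le N_x^+$, $\pl B\le B_x^+$ and $\pl X\le\eta_{\pl X}B_x^+$. If initially $\pl k=\kappa_x$, $\pl N=N_x$, $\pl B=B_x$ and $\pl X=\eta_{\pl X}B_x$, then some run attains all these bounds.
\end{lemma}
\begin{proof}
We use induction on the height of $x$. The choice \textbf{skip} is harmless, as exit values are at least entry values. Otherwise, by Lemma~\ref{lem:fit}, the first recursive call satisfies the hypotheses at the left child. By induction, the second call satisfies them at the right child. The bounds now follow from Definition~\ref{def:tree}. To attain them, take $m$ to be the level of $\kappa_x$ and make every choice maximal.
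\end{proof}

\subsection{Buying permits}\label{sec:permits}

We now build a program \pr{Permits} that produces tokens, called \emph{permits}, and pays for them from two places $\cash$ and $\paint$. \emph{Spending at rate $v$} means cash spent plus $v$ times paint spent. The program receives a label, called its \emph{allowance}, in places $\pl g=(\pl g_0,\dots,\pl g_d)$. With allowance $\kappa_x$ and at rate $v_x$, a permit is meant to cost $c_x(v_x)$.

The program guesses a path from the root and pays a toll on each edge. We must keep it from skipping tolls, although the path is far longer than the number of places. To this end, the work is organised in nested \emph{jobs}. A job of level $m$ hires workers once, on a place $\pl H_m$, and then makes a limited number of \emph{passes}. In each pass, every worker may add one token to the output place $\pl O_m$. In a \emph{real} pass the path is extended, and the worker needs a token made by a job of level $m-1$. A \emph{free} pass needs no such tokens, but it uses up allowance and forbids all later real passes. Omitting a pass means hiring more workers, and this will cost more than all deeper tolls together.

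Formally, for $0\le m\le d$,
\begin{align*}
\pr{Permits}={}&\act{\pl k_d+n,\ \pl N+n,\ \pl B+2Kn,\ \pl W_d+2K,\ \pl U_d+K,\ \pl{go}+1};\\
&\act{\cash-1,\pl H_d+1}^*;\ \pr{Job}_d,\\
\pr{Job}_m\to{}&\pr{Free}_m\OR\act{\pl{go}-1};\act{\pl{go}+1};\ \act{\pl k_m-1};\ \pr{Pass}_m;\ \pr{Job}_m;\ \act{\pl k_m+1},\\
\pr{Free}_m\to{}&\textbf{skip}\OR\act{\pl{go}-1,\pl{stop}+1}^*;\ \act{\pl{stop}-1};\act{\pl{stop}+1};\ \act{\pl k_m-1,\pl g_m-1};\\
&\qquad\qquad\act{t\le\pl H_m:\pl O_m+t};\ \pr{Free}_m;\ \act{\pl k_m+1}.
\end{align*}
The permits are the tokens on $\pl O_d$. The real pass $\pr{Pass}_m$ is a scope for $\{\pl H_{m-1},\pl O_{m-1},\pl U_{m-1},\pl W_{m-1}\}$, without the last two places if $m=0$. It chooses a direction, left or right, and performs four steps.
\begin{enumerate}
\item \emph{Hire.} Execute
\begin{align*}
&\act{h\le\pl W_ma,\ h\le\pl N\pl W_mb:\ \pl H_{m-1}+h,\ \cash-a-b}&&\text{(left), or}\\
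&\act{h\le\pl W_ma,\ h\le\pl N\pl U_mb:\ \pl H_{m-1}+h,\ \cash-a,\ \paint-b}&&\text{(right).}
\end{align*}
If $m=0$, then also execute $\act{t\le(\pl N+1)\pl H_{-1}:\pl O_{-1}+t}$.
\item \emph{Turn.} For all $i\ge m$, use \pr{Mul} to multiply $\pl W_i$ by $K\pl M$, and $\pl U_i$ by $K(\pl M+4)$ (left) or $K(\pl M-5)$ (right). If $m\ge1$, execute $\act{t\le\pl W_m:\pl W_{m-1}+t}$ and $\act{t\le\pl U_m:\pl U_{m-1}+t}$. Then multiply $\pl W_i$ and $\pl U_i$ by $\pl N+1$ for all $i\ge m$. Finally, multiply $\pl B$ by $\pl Q$.
\item \emph{Descend.} Execute $\pr{Expand}_m\{P\}$. Here $P$ first runs \pr{Walk} if the direction is right, and then runs $\pr{Job}_{m-1}$ if $m\ge1$.
\item \emph{Work.} Execute $\act{t\le\pl H_m:\ \pl O_{m-1}-t,\ \pl O_m+t}$.
\end{enumerate}
We always start \pr{Permits} with all its places empty, except $\cash$, $\paint$ and $\pl g$.

\begin{lemma}\label{lem:permits}
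Let $x$ be a node, and let $v$ be the rate of a node in the subtree of $x$. Consider a run of \pr{Permits} with allowance $g\lex\kappa_x$ that produces $p$ permits. Then one of the following holds.
\begin{enumerate}
\item[(i)] We have $g=\kappa_x$, the run spends at least $c_x(v)p$ at rate $v$, and it ends with $\pl N\le N_x$ and $\pl B\le B_x$.
\item[(ii)] The run spends at least $(c_x(v)+\frac34s_x)p$ at rate $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{position} of the run starts at $o$, and each real pass moves it to the child in the chosen direction. A \emph{job} is an execution of $\pr{Job}_m$ launched by \pr{Permits} or by step~3, including its recursive calls of $\pr{Job}_m$ and $\pr{Free}_m$. We regard the extra instruction in step~1 of $\pr{Pass}_0$ as a \emph{trivial} job of level $-1$. Thus each real pass launches one job.

If a job $J$ is launched by a pass that moves from $y$ to $y'$, define its capacity $a_J=N_y+1$ and its toll $\ell_J=\ell_{y'}(v)$. For the outermost job, put $a_J=n$ and $\ell_J=1/n$. When a real pass of level $m$ begins, the places $\pl k_i$ with $i<m$ are empty. Hence a non-trivial job $J$ makes at most $a_J$ passes. Call it \emph{short} if it makes fewer. Trivial jobs are not short.

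\smallskip\noindent\emph{The cost of workers.} Let $\Pi_i$ be the product of the capacities of the open jobs of level at least $i$. We claim that whenever a real pass begins at position $y$, the pair $(\pl k,\pl N)$ fits $y$, and
\begin{equation}\label{eq:res}
\pl B\le B_y,\qquad\pl W_i\le B_y/\Pi_i,\qquad\pl U_i\le v_yB_y/\Pi_i
\end{equation}
for every level $i$ with an open job. This holds initially. Suppose it holds when some pass begins. By Lemma~\ref{lem:fit}, $y$ is internal, so the next position exists. Steps~2 and~3 establish the same statements for that position, by Lemma~\ref{lem:fit} and, after a right turn, Lemma~\ref{lem:walk}. When the next real pass begins, the bounded places have not grown and no entry of $\pl k$ is larger. This proves the claim. It also shows that $\pl N\le N_z$ and $\pl B\le B_z$ at the end of the run, where $z$ is the final position.

Let $\Pi_J$ be the product of the capacities of the jobs that strictly enclose $J$. By~\eqref{eq:res}, a worker hired in step~1 costs at least $\frac{\Pi_J}{B_y}(1+\frac1{N_y})$ after a left choice, and at least $\frac{\Pi_J}{B_y}(1+\frac{v/v_y}{N_y})$ after a right choice. In both cases this is $\Pi_Ja_J\ell_J$. The same formula holds for the outermost job.

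\smallskip\noindent\emph{The cost of output.} Define
\[
\lambda_J=\ell_J+\pi_J+\sum_{J'}\lambda_{J'},
\]
where $J'$ ranges over the jobs launched by the passes of $J$. The penalty $\pi_J$ is $\ell_J/a_J$ if $J$ is short, and $0$ otherwise. We claim that the workers of $J$ and of all jobs inside $J$ together cost at least $\Pi_J\lambda_J$ times the output of $J$.

For a trivial job, this holds because each worker yields at most $a_J$ tokens. Otherwise, write $a,\ell,\lambda$ for $a_J,\ell_J,\lambda_J$. Let $h$ be the number of workers and let $t_j\le h$ be the output of pass $j$. Let $\lambda_j=\lambda_{J'}$ if pass $j$ launches $J'$, and $\lambda_j=0$ if it is free. The output place of $J'$ is local to the pass, so $J'$ produces at least $t_j$ tokens. By induction, the total cost is at least $\Pi_J(a\ell h+\sum_ja\lambda_jt_j)$.

By Lemma~\ref{lem:est}(a,b), $\lambda_j\le4\varepsilon_y/K$ if $J$ was launched at $y$, and $\lambda_j\le4/(Kn^2)$ if $J$ is outermost. In both cases $a\lambda_j\le\ell\le\lambda$. Therefore
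\[
\sum_j(\lambda-a\lambda_j)t_j\ \le\ h\sum_j(\lambda-a\lambda_j)\ \le\ ha\ell .
\]
Indeed, the last sum equals $a\ell$ if there are $a$ passes, and it is at most $(a-1)(\ell+\ell/a)\le a\ell$ if $J$ is short. This proves the claim.

\smallskip\noindent\emph{The final position.} By the claim, the run spends at least $\Lambda p$, where $\Lambda=c_z(v)+\sum_J\pi_J$. A short job launched at $y$ has penalty at least $\varepsilon_y$, and a short outermost job has penalty $1/n^2$. On the other hand, Lemma~\ref{lem:est}(a,b) gives
\begin{equation}\label{eq:tail}
c_x(v)+s_x\le c_o(v)+1/n^2\qquad\text{and}\qquad c_x(v)+s_x\le c_{y'}(v)+\varepsilon_y
\end{equation}
for every edge $(y,y')$ on the path from $o$ to $x$. There are four cases.
\begin{itemize}
\item If $z$ is a proper descendant of $x$, then (ii) holds by Lemma~\ref{lem:est}(b).
\item If the paths to $z$ and $x$ diverge at a node $y$, then (ii) holds by Lemma~\ref{lem:est}(c) and~\eqref{eq:tail}.
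\item If $z$ is on the path to $x$ and some job is short, then (ii) holds by~\eqref{eq:tail}.
\item Suppose $z$ is on the path to $x$ and no job is short. Until the first free pass, the label of the current position has the following form. At a level with an open job, its entry is the capacity of that job minus the number of passes begun. At other levels it is $0$. Indeed, a real pass of level $m$ begins only when no lower job is open, so the label has level $m$, and the pass changes it as in Definition~\ref{def:tree}. A job closes only when its capacity is used up.

All passes that begin after the last real one are free. So the run makes $\kappa_z(i)$ free passes of level $i$, and $\kappa_z\le g$ componentwise. Hence $\kappa_z\lex g\lex\kappa_x$. Labels decrease strictly along branches, so $z=x$ and $g=\kappa_x$. This is (i).\qedhere
\end{itemize}
\end{proof}

Below, ``for all sufficiently divisible $p$'' means for all multiples $p$ of some positive integer.

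\begin{lemma}\label{lem:permits-exact}
For all sufficiently divisible $p$, \pr{Permits} has a run with allowance $\kappa_x$ that produces $p$ permits from exactly $c_x(0)p$ cash and $\sigma_xp$ paint, and ends with $\pl N=N_x$ and $\pl B=B_x$.
\end{lemma}
\begin{proof}
Follow the path to $x$ with real passes. Make all multiplications, copies, expansions and walks maximal, so that~\eqref{eq:res} holds with equality. Then fill the open jobs with free passes. As in the last case above, this takes exactly the allowance $\kappa_x$. Let each job $J$ hire $p/(\Pi_Ja_J)$ workers at the least cost, and use them all in every pass. Then $J$ produces $p/\Pi_J$ tokens, which is what the enclosing pass needs. Its workers cost exactly $p\ell_J$ at every rate $v$, so the total is $pc_x(v)$ for every $v$.
\end{proof}

\section{Hardness of Reachability}\label{sec:reach}

\subsection{The recursive program}\label{sec:node}

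The tokens to be processed pass through five \emph{stages}, held on places $\pl f_0,\dots,\pl f_4$. A token at stage $i\le3$ may carry one unit of paint, and then it sits on $\pl f_i^\bullet$ instead. The recursion is controlled by a second copy $\pl k',\pl N',\bar{\pl N}'$ of the places $\pl k,\pl N,\bar{\pl N}$. We write $\pr{Down}'_m$ for the corresponding copy of $\pr{Down}_m$.

A \emph{phase} with input stage $i$ and final instruction $I$ is the program
\[
\local C\ \bigl\{\,\pr{Load};\ \act{\pl f_i^\bullet-1,\ \pl f_i+1,\ \paint+1}^*;\ \pr{Permits};\ I\,\bigr\}.
\]
The set $C$ contains all places of \pr{Permits}, except $\cash$ and those local to a pass. The loop \emph{strips} paint from input tokens. We use three kinds of phases, in which $t$ counts plain outputs and $u$ counts painted ones.
\begin{itemize}
\item \pr{Leaf} has input stage $0$ and final instruction $\act{\textit{true}:\ \pl f_0-t,\ \pl O_d-t,\ \pl f_4+t}$.
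\item $\pr{Open}_m$ has input stage $0$ and final instruction
\[
\act{4u\le\pl Ma:\ \ \pl f_0-16(t+u),\ \ \pl O_d-7(t+u),\ \ \paint-u-a,\ \ \pl f_1+t,\ \ \pl f_1^\bullet+u}.
\]
\item $\pr{Mid}_m$ has input stage $2$ and final instruction
\begin{align*}
\bigl\langle\,&9t\le\pl Ma_1,\quad9u\le(\pl M+4)a_2,\quad36u\le\pl M(\pl M+4)a_3,\quad\zeta(t+u)\le\pl B\pl N\pl M(\pl N+1)a_4:\\
&\pl f_2-t-u,\ \ \pl O_d-t-u,\ \ \cash-a_1-a_2-a_3-a_4,\ \ \paint+a_2-u,\ \ \pl f_3+t,\ \ \pl f_3^\bullet+u\,\bigr\rangle.
\end{align*}
\end{itemize}
In \pr{Leaf}, the program \pr{Load} is empty. In the other two phases it consists of $\act{t\le\pl k'_m+1:\pl g_m+t}$, and of $\act{t\le\pl k'_j:\pl g_j+t}$ for all $j>m$. Now define
\[
\pr{Node}\ \to\ \pr{Leaf}\OR\pr{Down}'_m\{\pr{Open}_m;\ \pr{Left};\ \pr{Mid}_m;\ \pr{Right}\}\qquad(0\le m\le d).
\]
Here \pr{Left} is one call of \pr{Node} inside three nested brackets $[\,a\mid\cdot\mid b\,]$, and \pr{Right} is one call of \pr{Node} inside two. The brackets are as follows.
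\[
\begin{array}{l|l|l}
 & a & b\\\hline
\pr{Left} & \act{\pl f_1-1,\ \pl f_0+4} & \act{\pl f_4-4,\ \pl f_2+1}\\
 & \act{\pl f_1^\bullet-1,\ \pl f_0+4} & \act{\pl f_4-4,\ \pl f_2^\bullet+1}\\
 & \act{\pl f_1^\bullet-1,\ \pl f_0+3,\ \pl f_0^\bullet+1} & \act{\pl f_4-4,\ \pl f_2+1}\\\hline
\pr{Right} & \act{\pl f_3-1,\ \pl f_0+4} & \act{\pl f_4+12}\\
 & \act{\pl f_3^\bullet-1,\ \pl f_0+3,\ \pl f_0^\bullet+1} & \act{\pl f_4+12}
\end{array}
\]
In the intended run, $16$ tokens of stage $0$ are packed into one token of stage $1$. It receives $7$ permits, sends $4$ tokens through the left call, receives one more permit, and sends $4$ tokens through the right call. It ends as $16$ tokens of stage $4$. The constraints in \pr{Open} and \pr{Mid} change the value of paint from $v_x$ to $v_l$, and from $v_l$ to $v_r$.

\begin{lemma}\label{lem:phase}
Consider a run of a phase whose allowance is lexicographically at most $\kappa_x$. Suppose it spends $\mu$ cash and strips $\nu$ tokens. For \pr{Open} and \pr{Mid}, suppose that $x$ is internal, with children $l,r$. Then
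\begin{align*}
\mu+v_x\nu&\ge L_xt&&\text{for \pr{Leaf}},\\
\mu+v_x\nu&\ge C_x(t+u)+v_lu&&\text{for \pr{Open}},\\
\mu+v_l\nu&\ge C'_x(t+u)+v_ru&&\text{for \pr{Mid}}.
\end{align*}
\end{lemma}
\begin{proof}
Let $v$ be the rate on the left-hand side. Since $\paint$ is local, $\mu+v\nu$ is at least the spending of \pr{Permits} plus the net spending of the final instruction. Apply Lemma~\ref{lem:permits}.

Suppose (i) holds. For \pr{Leaf}, the allowance is $0$, so $x$ is a leaf and $L_x=c_x(v_x)$. For the other phases we use $\pl N\le N_x$ and $\pl B\le B_x$. The instruction of \pr{Open} spends $v_x(u+a)\ge v_lu$. Writing $M=M_x$, the instruction of \pr{Mid} spends
\begin{align*}
a_1+(1-v_l)a_2+a_3+a_4+v_lu&\ \ge\ \frac{9t}M+\Bigl(\frac{9(1-v_l)}{M+4}+\frac{36}{M(M+4)}+v_l\Bigr)u+\zeta\varepsilon_x(t+u)\\
&\ =\ \Bigl(\frac9M+\zeta\varepsilon_x\Bigr)(t+u)+v_ru,
\end{align*}
since $v_r=v_l(M-5)/(M+4)$. Adding the cost of the permits gives the three bounds.

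Suppose (ii) holds. For \pr{Leaf}, it suffices that $\gamma\le\frac34$. In the other phases the instruction spends at least $vu$, whatever $\pl N$ and $\pl B$ are. This falls short of the amounts above by $O(s_x/K)$ per output token. The surcharge of $\frac34s_x$ per permit covers the difference.
\end{proof}

\subsection{No run beats the nominal cost}\label{sec:sound}

A \emph{price list} assigns the price $1$ to $\cash$, a rational price to each $\pl f_i$ and $\pl f_i^\bullet$, and $0$ to all other places. It extends linearly to markings and terminals. Consider the following vectors, indexed by the stages $0,\dots,4$:
\begin{align*}
w&=(1,16,16,16,1), & \varphi^+&=(0,-3,0,0,1),\\
\theta&=(0,7,11,12,1), & \varphi^-&=(-1,-5,-3,-3,0).
\end{align*}
We call $w_i$ the \emph{size} of a token at stage $i$. Phases and bracket pairs preserve the total size, and hence so do \pr{Node}, \pr{Left} and \pr{Right}. For each node $x$, define two price lists by
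\[
\Psi_x^\pm(\pl f_i)=\theta_iL_x+\varphi_i^\pm s_x,\qquad\Psi_x^\pm(\pl f_i^\bullet)=\Psi_x^\pm(\pl f_i)+v_x .
\]
Note that $\Psi_x^-\le\Psi_x^+$, that $\Psi_x^+(\pl f_0)=0$, and that $\Psi_x^-(\pl f_4)=L_x$.

\begin{lemma}\label{lem:sound}
Consider a run of \pr{Node} from a marking $X$ to a marking $Y$, where $(\pl k',\pl N')$ fits $x$ in $X$. Then the run restores $\pl k'$, ends with $\pl N'\le N_x^+$, and satisfies $\Psi_x^-(Y)\le\Psi_x^+(X)$.
\end{lemma}
\begin{proof}
We use induction on the height of $x$. The claims on $\pl k'$ and $\pl N'$ follow as in Lemma~\ref{lem:walk}. For the inequality, we repeatedly use the following observation.

\smallskip
$(*)$ Let $\Phi\ge\Phi'$ be price lists. Let $\tilde\Phi$ agree with $\Phi$ on the input stage of a phase, and with $\Phi'$ elsewhere. If a run of the phase from $Z$ to $Z'$ does not increase $\tilde\Phi$, then $\Phi'(Z')\le\tilde\Phi(Z')\le\tilde\Phi(Z)\le\Phi(Z)$.

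\smallskip
If the run chooses \pr{Leaf}, apply $(*)$ to $\Psi_x^+\ge\Psi_x^-$. The change in $\tilde\Phi$ is $L_xt-\mu-v_x\nu$, which is at most $0$ by Lemma~\ref{lem:phase}.

Otherwise, $x$ has children $l,r$ by Lemma~\ref{lem:fit}. The first recursive call starts from a marking that fits $l$, and by induction the second starts from one that fits $r$. In both phases the allowance is componentwise at most the value of $\pl k'$ in $X$, so Lemma~\ref{lem:phase} applies. Let $X_1,X_2,X_3$ be the markings after \pr{Open}, \pr{Left} and \pr{Mid}.

\smallskip\noindent\emph{The recursive calls.} Each of the five bracket pairs $(a,b)$ satisfies $\Psi_y^+(a)+\Psi_y^-(b)=0$ for every node $y$. So the induction hypothesis extends from the calls to \pr{Left} and \pr{Right}. As size is preserved, we may also shift the prices by any multiple of $w$. Thus for any $\alpha,\beta$, the lists
\[
\Phi_1=\Psi_l^++\alpha w,\qquad\Phi_2=\Psi_l^-+\alpha w,\qquad\Phi_3=\Psi_r^++\beta w,\qquad\Phi_4=\Psi_r^-+\beta w
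\]
satisfy $\Phi_2(X_2)\le\Phi_1(X_1)$ and $\Phi_4(Y)\le\Phi_3(X_3)$. Choose $\alpha$ so that $\Phi_1(\pl f_1)=C_x$. Then $\Phi_2(\pl f_2)=C_x+4L_l$. Choose $\beta$ so that $\Phi_3(\pl f_3)=\Phi_2(\pl f_2)+C'_x$. By Lemma~\ref{lem:identity},
\begin{equation}\label{eq:exit}
16\,\Phi_4(\pl f_4)=\Phi_3(\pl f_3)+4L_r=16L_x .
\end{equation}

\smallskip\noindent\emph{Prices fall.} Write $c=c_x(v_x)$ and $s=s_x$. By Lemma~\ref{lem:est}, the following hold up to errors of $O(s/K)$:
\[
L_x\approx c+s/2,\qquad L_l\approx L_r\approx c+s,\qquad C'_x\approx c,\qquad s_l\approx s_r\approx0,\qquad v_l\approx v_r\approx v_x .
\]
Since $C_x=7c$, we get $16\alpha\approx-7s$ and $16\beta\approx-8s$. The table below gives $(\Phi(\pl f_i)-\theta_iL_x)/s$ up to $O(1/K)$. It also applies to the painted places, after subtracting $v_x$ from their prices.
\[
\begin{array}{c|ccccc}
\Phi & i=0 & i=1 & i=2 & i=3 & i=4\\\hline
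\Psi_x^+ & 0 & -3 & 0 & 0 & 1\\
\Phi_1,\Phi_2 & -7/16 & -7/2 & -3/2 & -1 & 1/16\\
\Phi_3,\Phi_4 & -1/2 & -9/2 & -5/2 & -2 & 0\\
\Psi_x^- & -1 & -5 & -3 & -3 & 0
\end{array}
\]
Each entry exceeds the one below it by at least $1/16$, with one exception. The last two entries of the last column are equal, and by~\eqref{eq:exit} the corresponding prices are exactly equal. So for large $K$ we have $\Psi_x^+\ge\Phi_1$, $\Phi_2\ge\Phi_3$ and $\Phi_4\ge\Psi_x^-$.

\smallskip\noindent\emph{The phases.} Apply $(*)$ to \pr{Open} with $\Psi_x^+\ge\Phi_1$, and to \pr{Mid} with $\Phi_2\ge\Phi_3$. The changes in $\tilde\Phi$ are
\[
C_x(t+u)+v_lu-\mu-v_x\nu\qquad\text{and}\qquad C'_x(t+u)+v_ru-\mu-v_l\nu,
\]
respectively. Both are at most $0$ by Lemma~\ref{lem:phase}. Altogether,
\[
\Psi_x^-(Y)\le\Phi_4(Y)\le\Phi_3(X_3)\le\Phi_2(X_2)\le\Phi_1(X_1)\le\Psi_x^+(X).\qedhere
\]
\end{proof}

\subsection{Some run attains the nominal cost}

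\begin{lemma}\label{lem:complete}
For every node $x$ there is a rational $\rho_x\in[0,\frac1{32}]$ such that the following holds for all sufficiently divisible $F$. Start with $\pl k'=\kappa_x$, $\pl N'=N_x$, enough cash, and $F$ tokens at stage $0$, of which $\rho_xF$ are painted. Then some run of \pr{Node} turns them into $F$ tokens at stage $4$, spends exactly $(L_x-v_x\rho_x)F$ cash, and ends with $\pl N'=N_x^+$.
\end{lemma}
\begin{proof}
We use induction on the height of $x$. In every phase we load the allowance $\kappa_x$, strip all input tokens, use the run of Lemma~\ref{lem:permits-exact}, and satisfy all constraints of the final instruction with equality. If no paint or permit is left over, the inequalities of Lemma~\ref{lem:phase} then hold with equality.

At a leaf, use \pr{Leaf} and put $\rho_x=\sigma_x$. At an internal node, let $m$ be the level of $\kappa_x$, let $T=F/16$, and put
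\[
\rho'=\sigma_x+4\rho_r\frac{M_x-5}{M_x+4},\qquad\rho''=\rho'+4\rho_l,\qquad16\rho_x=7\sigma_x+\Bigl(1+\frac4{M_x}\Bigr)\rho''.
\]
By Lemma~\ref{lem:est}(b) and induction, $\rho''\le\frac{17}{64}$ and $\rho_x\le\frac1{32}$.

The phase \pr{Open} produces $T$ tokens, of which $\rho''T$ are painted. In \pr{Left}, we send $\rho'T$ painted tokens through the second bracket, $4\rho_lT$ through the third, and the plain ones through the first. So the left call receives $4T$ tokens with the painted fraction $\rho_l$. Next, \pr{Mid} receives $T$ tokens, of which $\rho'T$ are painted, and produces $T$ tokens, of which $4\rho_rT$ are painted. So the right call receives $4T$ tokens with the painted fraction $\rho_r$. The run ends with $16T$ tokens at stage $4$.

By the definitions of $\rho_x$ and $\rho'$, neither phase leaves any paint. Hence the four parts spend the following amounts of cash, in units of $T$:
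\[
C_x+v_l\rho''-16v_x\rho_x,\qquad4(L_l-v_l\rho_l),\qquad C'_x+4v_r\rho_r-v_l\rho',\qquad4(L_r-v_r\rho_r).
\]
By Lemma~\ref{lem:identity}, their sum is $16(L_x-v_x\rho_x)$.
\end{proof}

\subsection{Reduction from two-counter machines}\label{sec:reduction}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
Put $b=1/n+\gamma s_o$ and $q=32K^2n^2$, so that $qb$ and $q\gamma$ are integers. The program starts with
\[
\act{\pl f_0+q,\ \cash+qb,\ \pl D+q\gamma}^*;\quad\act{\pl f_0-2,\ \pl f_0^\bullet+2,\ \cash-1}^*;\quad\act{\pl k'_d+n,\ \pl N'+n};\quad\pr{Node}.
\]
This part is enclosed in a scope for the primed places and the places of all five stages, in which the places of stages $0$ to $3$ are tested. Then, in a scope for the set $C$ of Section~\ref{sec:node}, the program runs
\[
\act{\pl k_d+n,\ \pl N+n,\ \pl B+2Kn};\quad\pr{Walk};\quad\act{t\le\pl B\pl N:\pl E+t}.
\]
By Lemma~\ref{lem:walk}, this gives $\pl E\le A$, and equality can be attained.

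Suppose the first loop creates $F$ tokens, so that $\pl D=\gamma F$. Since $v_o=1/2$, the marking has $\Psi_o^+$-value $bF$ when \pr{Node} starts. By the test and the preservation of size, \pr{Node} ends with $F$ tokens at stage $4$ and none at the other stages. Lemma~\ref{lem:sound} gives $\cash+L_oF\le bF$. As $L_o=b-\gamma/A$, this says that $\cash\le\pl D/A$.

Conversely, let $F$ be sufficiently divisible and paint $\rho_oF$ tokens. The run of Lemma~\ref{lem:complete} leaves exactly $(b-L_o)F=\pl D/A$ cash. It never runs out of cash, since \pr{Node} does not increase $\cash$.

There are seven families of $d+O(1)$ places, namely $\pl k,\pl k',\pl g,\pl H,\pl O,\pl U,\pl W$, and $O(1)$ other places. Lemmas~\ref{lem:scope} and~\ref{lem:instr} add $d+O(1)$ more. The bound on $A$ is Lemma~\ref{lem:growth}.
\end{proof}

\begin{theorem}\label{thm:reach}
\pr{Reach} is $\FF_{\omega^\omega}$-hard, and it is $\FF_{\omega^d}$-hard in dimension $8d+O(1)$.
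\end{theorem}
\begin{proof}
After the program of Theorem~\ref{thm:triple}, simulate a two-counter machine on places $\pl c_1,\pl c_2$. An increment moves a token from $\cash$ to $\pl c_i$, and a decrement moves it back. So $C=\cash+\pl c_1+\pl c_2$ stays constant. A zero test of $\pl c_i$ is simulated by
\[
\act{\pl E-1};\quad\act{t\le\cash+\pl c_{3-i}:\ \pl D-t}.
\]
After acceptance, the program may repeat the dummy test $\act{\pl E-1};\act{t\le\cash+\pl c_1+\pl c_2:\pl D-t}$. Finally, it may empty $\cash,\pl c_1,\pl c_2$ and $\pl E$. We ask for a run that ends in the empty marking.

Such a run makes at most $A$ tests. Each removes at most $C$ tokens from $\pl D$, and together they remove at least $AC$. So each removes exactly $C$, and every tested counter was zero. Conversely, an accepting computation with at most $A$ zero tests can be simulated from $(A,C,AC)$ for large $C$.

Now take a language in $\FF_\alpha$ and an input of length $j$. In elementary time we obtain a two-counter machine that accepts if and only if the input is in the language. If it accepts, it does so within $F_\alpha(p(j))$ steps, for a fixed $p\in\mathcal F_{<\alpha}$. For $\alpha=\omega^d$, take $n=p(j)+1$. For $\alpha=\omega^\omega$, take $d=n=p(j)+1$. In both cases $F_\alpha(p(j))=F_{\omega^d}(n-1)\le A$.
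\end{proof}

\section{Coverability, Deadlock-freeness, Termination and Boundedness}\label{sec:other}

We finish the proof of Theorem~\ref{thm:main} with standard reductions.

\subsection{Coverability and deadlock-freeness}

Enclose the program of Theorem~\ref{thm:reach} in one more scope, which tests all its places. The resulting net $\mathcal N$ can reach its final state if and only if the machine accepts. This gives the lower bounds for \pr{Cover}; compare~\cite{LST15}. For \pr{DLFree}, add an idle loop to every state except the final one, which has no outgoing transition.

For the upper bounds, \pr{Cover} reduces to \pr{Reach} by emptying the stack and discarding surplus tokens at the end. Whether a configuration is a deadlock depends only on its state, its top stack symbol, and its marking truncated at the largest constant of the net. So \pr{DLFree} reduces to exponentially many instances of \pr{Reach}.

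\subsection{Termination and boundedness}

We give the net $\mathcal N$ a weakly computed time limit, as is done for lossy machines in~\cite{Schn10}. Let $S=N_o^+$. Then $d,n\le S$, and the tree has at most $S$ internal nodes, since each of them triples $N$. Each update in Definition~\ref{def:tree} raises the product $BN$ at most to its fifth power. So all entry and exit values are bounded by an elementary function of $S$.

In the run of Lemma~\ref{lem:complete}, every amount of cash, paint, workers, output or stage tokens is a rational multiple of $F$. These rationals are obtained from the entry values by polynomially many arithmetic operations in $S$. If the machine accepts, it does so within $S$ steps, by Lemma~\ref{lem:growth}. Hence $F$, and with it the length of a run of $\mathcal N$ to its final state, can be bounded by $e(S)$ for a fixed tower of exponentials $e$.

Prefix $\mathcal N$ with a program on fresh places that puts up to $e(S)$ tokens on a place $\pl{time}$. It runs \pr{Walk} from the root with all \pr{Scale} steps deleted, followed by a fixed terminating Petri net that weakly computes $e$. This prefix has no infinite run: its calls follow a subtree of our finite tree by Lemma~\ref{lem:fit}, and each of its loops is bounded. Let every transition of $\mathcal N$ consume a token from $\pl{time}$. Finally, add a loop on the final state that produces tokens.

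If the machine accepts, the new net is neither terminating nor bounded. Otherwise all its runs are finite, and it is bounded by K\H{o}nig's lemma. The dimension is still $O(d)$. This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}

We have shown that five basic problems for pushdown nets are hyper-Ackermann-complete. So the algorithms of~\cite{LPS14} and~\cite{GKM26} lie in the optimal fast-growing class, and a stack makes reachability strictly harder than a hierarchy of inhibitor arcs does. We have not tried to save places. The least dimension in which reachability is not primitive recursive remains open, as does the exact number of places needed for each level $\omega^d$. Our grammars have unbounded index, and we do not know whether reachability for grammars of finite index is primitive recursive in each fixed dimension.

\begin{thebibliography}{99}
\small
\bibitem{ACDJS17} S.~Akshay, S.~Chakraborty, A.~Das, V.~Jagannath and S.~Sandeep. On Petri nets with hierarchical special arcs. In \emph{CONCUR}, 2017. arXiv:1707.01157.
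\bibitem{AG11} M.~F. Atig and P.~Ganty. Approximating Petri net reachability along context-free traces. In \emph{FSTTCS}, 2011. arXiv:1105.1657.
\bibitem{CJLLO23} W.~Czerwi\'nski, I.~Jecker, S.~Lasota, J.~Leroux and \L.~Orlikowski. New lower bounds for reachability in vector addition systems. In \emph{FSTTCS}, 2023. arXiv:2310.09008.
\bibitem{CLLLM21} W.~Czerwi\'nski, S.~Lasota, R.~Lazi\'c, J.~Leroux and F.~Mazowiecki. The reachability problem for Petri nets is not elementary. \emph{J.~ACM}, 68(1), 2021.
\bibitem{CO21} W.~Czerwi\'nski and \L.~Orlikowski. Reachability in vector addition systems is Ackermann-complete. In \emph{FOCS}, 2021.
\bibitem{GCL25} R.~Guttenberg, W.~Czerwi\'nski and S.~Lasota. Reachability and related problems in vector addition systems with nested zero tests. In \emph{LICS}, 2025.
\bibitem{GKM26} R.~Guttenberg, E.~Keskin and R.~Meyer. PVASS reachability is decidable. In \emph{LICS}, 2026. arXiv:2504.05015.
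\bibitem{Hack76} M.~Hack. The equality problem for vector addition systems is undecidable. \emph{Theoret. Comput. Sci.}, 2(1), 1976.
\bibitem{LT17} R.~Lazi\'c and P.~Totzke. What makes Petri nets harder to verify: stack or data? In \emph{Concurrency, Security, and Puzzles}, Springer, 2017.
\bibitem{Ler21} J.~Leroux. The reachability problem for Petri nets is not primitive recursive. In \emph{FOCS}, 2021.
\bibitem{LPSS19} J.~Leroux, M.~Praveen, Ph.~Schnoebelen and G.~Sutre. On functions weakly computable by pushdown Petri nets and related systems. \emph{Log. Methods Comput. Sci.}, 15(4), 2019.
\bibitem{LPS14} J.~Leroux, M.~Praveen and G.~Sutre. Hyper-Ackermannian bounds for pushdown vector addition systems. In \emph{CSL-LICS}, 2014.
\bibitem{LS19} J.~Leroux and S.~Schmitz. Reachability in vector addition systems is primitive-recursive in fixed dimension. In \emph{LICS}, 2019.
\bibitem{LST15} J.~Leroux, G.~Sutre and P.~Totzke. On the coverability problem for pushdown vector addition systems in one dimension. In \emph{ICALP}, 2015.
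\bibitem{Rei08} K.~Reinhardt. Reachability in Petri nets with inhibitor arcs. \emph{Electron. Notes Theor. Comput. Sci.}, 223, 2008.
\bibitem{Sch16} S.~Schmitz. Complexity hierarchies beyond elementary. \emph{ACM Trans. Comput. Theory}, 8(1), 2016.
\bibitem{Schn10} Ph.~Schnoebelen. Revisiting Ackermann-hardness for lossy counter machines and reset Petri nets. In \emph{MFCS}, 2010.
\end{thebibliography}

\appendix
\section{Appendix}

\subsection{Eliminating instructions}\label{app:instr}

\begin{proof}[Proof of Lemma~\ref{lem:instr}]
Clear the denominators in all constraints. We use the classical fact that polynomials with non-negative integer coefficients are weakly computable~\cite{Hack76}: there is a net which, given the arguments on its input places and with its other places empty, can output any number up to the value of the polynomial, and no more. An instruction is replaced by a scope on scratch places that performs four steps.
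\begin{enumerate}
\item For each place $\pl p$ that occurs in a constraint, a loop moves tokens from $\pl p$ to a tested scratch place. Each iteration also adds a token to the corresponding input of every polynomial. A second loop moves tokens from the tested place back to $\pl p$.
\item For each variable, a loop chooses its value. Each iteration adds a token to the corresponding input of every polynomial. It also adds the coefficients of the variable to tested scratch places, which hold the left-hand sides and the positive and negative parts of the update.
\item For each constraint, the right-hand side is weakly computed. A loop then removes tokens in pairs from the result and from the left-hand side.
\item Loops apply the positive parts of the update, and then the negative parts, consuming the corresponding scratch tokens.
\end{enumerate}
The tests ensure that the places read are restored, that each left-hand side is at most the computed value, and that the update is applied in full. Step~1 may read less than the content of a place, but this only tightens the constraints, since the polynomials are monotone. Conversely, every execution of the instruction is simulated by reading all places in full. Instructions are never nested, so they can share their scratch places.
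\end{proof}

\subsection{Growth of the tree}\label{app:growth}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
The value $N_x^+$ depends only on $\kappa=\kappa_x$ and $N=N_x\ge1$. Call it $G_\kappa(N)$. Then $G_0(N)=N$ and $G_\kappa(N)=G_{\kappa'}(G_{\kappa'}(3N))$, where $\kappa'$ is the label of the children. Let $\alpha(\kappa)=\omega^{d-1}\kappa(d)+\dots+\omega^0\kappa(1)$. We show by induction on $\kappa\ne0$ that
\[
G_\kappa(N)\ge F_{\alpha(\kappa)}^{\kappa(0)+1}(N).
\]
Write $\alpha=\alpha(\kappa)$ and $\alpha'=\alpha(\kappa')$, and let $m$ be the level of $\kappa$.
\begin{itemize}
\item If $\kappa=e_0$, then $G_\kappa(N)=3N\ge N+2=F_0^2(N)$.
\item If $m=0$ and $\kappa'\ne0$, then $\alpha'=\alpha$ and $G_\kappa(N)\ge F_\alpha^{2\kappa(0)}(3N)\ge F_\alpha^{\kappa(0)+1}(N)$.
\item If $m=1$, then $\alpha=\alpha'+1$ and $G_\kappa(N)\ge F_{\alpha'}^{N+2}(3N)\ge F_\alpha(N)$.
\item If $m\ge2$, then $\alpha$ is a limit, $\alpha'=\alpha(N)$, and $G_\kappa(N)\ge F_{\alpha'}(3N)\ge F_\alpha(N)$.
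\end{itemize}
At the root this gives $N_o^+\ge F_{\omega^{d-1}\cdot n}(n)\ge F_{\omega^d}(n-1)$.
\end{proof}

\end{document}
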